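\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Erasing loops from planar Brownian motion]{Every way of erasing loops from planar Brownian motion leaves a curve of dimension greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the curves whose points are visited in order by a planar Brownian motion. They include the outcome of every procedure that erases loops, even one that sees the whole path in advance. We show that there is a constant $\Delta>1$ such that, almost surely, all of these curves have Hausdorff dimension at least $\Delta$. In particular, none of them is rectifiable. The same exponent bounds from below the length of the lattice paths that occur as subsequences of planar simple random walk. This decides, for time-ordered curves, whether the percolation dimension of planar Brownian motion equals one. For curves that may go back in time the question remains open.
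\end{abstract}

\maketitle

\section{Introduction}

Consider a standard Brownian motion $B$ in $\R^2$ started at the origin. Burdzy \cite{Bur90} defined the \emph{percolation dimension} of a set as the infimum of the Hausdorff dimensions of the arcs that it contains. Its value for the range of $B$ is a long-standing open problem \cite[Selected open problems, (2)]{MP10}. It is not known whether this value exceeds $1$, nor whether the range contains a rectifiable arc.

The natural way to find a short curve in the range is to erase loops, and we ask whether this can bring the dimension down to $1$. Call a nonconstant continuous map $\gamma:[0,1]\to\R^2$ a \emph{chronological curve} if
\[
\gamma=B\circ\tau\qquad\text{for some nondecreasing }\tau:[0,1]\to[0,\infty).
\]
The jumps of $\tau$ are the erased loops. No adaptedness is required, so $\tau$ may depend on the entire Brownian path.

We also use a finite version of this notion. For $\rho>0$, a \emph{$\rho$-chain} is a sequence of times $t_0\le t_1\le\dots\le t_m$ such that
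\[
|B(t_i)-B(t_{i-1})|\le\rho\qquad\text{for all }1\le i\le m.
\]
Its \emph{length} is $m$ and its \emph{extent} is $|B(t_m)-B(t_0)|$. A $1$-chain is simply called a \emph{chain}. Let $\ell(T,D)$ be the smallest length of a chain in $[0,T]$ of extent at least $D$, with $\ell(T,D)=\infty$ if there is none.

\begin{theorem}\label{main}
There is a constant $\Delta\in(1,5/4]$ with the following properties.
\begin{itemize}
\item[(1)] Almost surely, the range of every chronological curve has Hausdorff dimension at least $\Delta$.
\item[(2)] For every $a\in(0,1/2)$,
\[
\frac{\log \ell(T,T^a)}{\log T}\longrightarrow a\Delta\qquad\text{in probability as }T\to\infty.
\]
\end{itemize}
\end{theorem}

Now let $X$ be simple random walk on $\Z^2$. Deleting loops from $(X_0,\dots,X_n)$ in any order leaves a nearest-neighbour path that is a subsequence of the walk. The next theorem covers all such subsequences at once.

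\begin{theorem}\label{walk}
For every $s\in(1,\Delta)$ there is $C=C(s)$ such that, for all large $n$, the following holds with probability at least $1-n^{-3}$. If $0\le k_0\le\dots\le k_m\le n$ and $(X_{k_0},\dots,X_{k_m})$ is a nearest-neighbour path whose endpoints are at distance $D\ge(\log n)^C$, then $m\ge D^s$.
\end{theorem}

This also constrains arbitrary paths in the range of the walk.

\begin{corollary}\label{runs}
On the event of Theorem~\ref{walk}, let $(X_{k_0},\dots,X_{k_m})$ be any nearest-neighbour path with $m\ge1$ and $k_0,\dots,k_m\in[0,n]$, whose endpoints are at distance $D$. If $(k_i)$ is a concatenation of $w$ monotone runs, consecutive runs sharing an endpoint, then
\[
w\ge\frac D2\min\left\{\Big(\frac{D}{2m}\Big)^{1/(s-1)},\ (\log n)^{-C}\right\}.
\]
\end{corollary}

Thus, when $D$ is a power of $n$, a path of length $D^{1+o(1)}$ must change its direction in time $D^{1-o(1)}$ times. We do not prove that such paths fail to exist, so the unrestricted percolation dimension is not determined here. Nor do we prove that some chronological curve has dimension exactly $\Delta$.

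\subsection{Related work}

The closest lower bound is due to Pemantle \cite{Pem97}, who proved that the planar Brownian range contains no line segment. His theorem is an input to our proof. Cut points give nothing beyond the trivial bound $1$ in the plane, because they form a set of dimension $3/4$ \cite{LSW01}. To our knowledge, it was not known whether a chronological curve can be rectifiable.

Much more is known about one particular erasure. Loop-erased random walk has growth exponent $5/4$ \cite{Ken00,Mas09}. Zhan \cite{Zha11} constructed a loop erasure of planar Brownian motion whose reversal is radial $\mathrm{SLE}_2$. This is a chronological curve, and its dimension is $5/4$ \cite{Bef08}. These results concern a specific random curve, whereas Theorems~\ref{main} and~\ref{walk} must also rule out curves chosen to be as short as possible.

Graph distance on the range of random walk was studied by Burdzy and Lawler \cite{BL90}. In three dimensions, Shiraishi \cite{Shi26} recently related it to the minimal dimension of a curve in the Brownian range. Shi, Li and Deng \cite{SLD26} compared numerically the unrestricted, directed and time-ordered shortest paths, also in three dimensions. In the plane, the simulations of \cite{ZDH26} suggest that unrestricted distances are linear up to a logarithmic factor. The chemical distance exponent is known to equal $1$ for the critical random walk loop soup and for level sets of the metric graph Gaussian free field \cite{DL18,DW20}. If the same is true of the range of the walk, then Theorem~\ref{walk} shows that the time order changes the exponent.

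The general method for proving that random curves have dimension greater than one is that of Aizenman and Burchard \cite{AB99}. We follow their scheme in two places: a fixed gain in length at each scale is multiplied across scales, and a Cantor-type construction turns this into a dimension bound. Their hypothesis is an exponential bound, uniform in the scale, for crossing many separated regions. Recurrence prevents us from using it, as we explain next. Counting returns to a disc by means of the logarithmic escape probability is a standard device; see for instance \cite{DPRZ01}.

\subsection{Outline of the proof of Theorem~\ref{main}}

A union bound over short paths cannot work. Simple random walk stopped at distance $R$ hits a prescribed neighbour of its position with probability $1-O(1/\log R)$, provided that it is not near the boundary. A prescribed path with $k$ steps in the bulk is therefore a subsequence of the walk with probability at least $e^{-O(k/\log R)}$. There are $2^k$ paths using only north and east steps, so the expected number of very short subsequences is exponentially large. The reason is that the walk can retry a failed step, and a retry is almost free. The main task is to show that a chain cannot make many retries at most of its steps.

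Fix a chain and a scale $r$. We cut the chain into $N(r)$ pieces of displacement about $r$, and we cut the Brownian path into independent blocks of radius $r/4$. A \emph{visit} is a block that occurs during a piece and lies near that piece. Let $U(r)$ be the total number of visits. The numbers of visits of the successive pieces determine the visits themselves as stopping times. We can therefore take a union bound over these numbers instead of over chains.

If $U(r)$ is much larger than $N(r)$, then a fraction of order $1/\log M$ of the visits are followed by an escape to distance $Mr$. These escapes produce distinct visits at scale $Mr$. Up to a polylogarithmic error, this yields the recursive inequality
\begin{equation}\label{sketch}
U(r)\le C(M)\,N(r)+C\log M\cdot U(Mr).
\end{equation}
On the other hand, $N(r)$ is at least of order $MN(Mr)$. Since $\log M$ is much smaller than $M$, iterating \eqref{sketch} gives $U(r)\le KN(r)$, with a constant $K$ that is independent of the scale and of the chain. This is carried out in Section~\ref{sec-visits}.

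Most pieces therefore use a bounded number of blocks. Because the blocks are used in order, one of them carries a fixed fraction of the displacement of the piece. If the piece is almost straight, then this block almost contains a segment, which is rare by Pemantle's theorem. So at least half of the pieces gain a fixed factor in length upon refinement. Section~\ref{sec-length} proves this, and the same argument identifies the exponent $\Delta$. Section~\ref{sec-proof} deduces the results above.

\medskip
\noindent\textbf{Notational conventions.} We write $|\cdot|$ for the Euclidean norm, $\log$ for the natural logarithm, and $(\mathcal F_t)$ for the filtration of $B$. The constants $C_1,C_2,\dots$ are absolute. The parameter $T$ is always assumed to be large in terms of the constants fixed before it. When we say that a property of all chains holds with probability at least $1-\varepsilon$, we mean that it holds on a single event of that probability.

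\section{Visits and associated estimates}\label{sec-visits}

Fix a chain $t_0\le\dots\le t_m$ and write $z_i=B(t_i)$. For $r\ge1$, set $i_0=0$ and
\[
i_l=\min\{i>i_{l-1}:\ |z_i-z_{i_{l-1}}|\ge r\}
\]
as long as this set is nonempty. Let $N=N(r)$ be the last value of $l$ so obtained, and put $i_{N+1}=m$. The points $x_l=z_{i_l}$, $0\le l\le N$, are the \emph{$r$-vertices}. For $1\le l\le N+1$, the $l$-th \emph{piece} is the part of the chain with $i_{l-1}\le i\le i_l$. It is \emph{complete} if $l\le N$. By construction,
\begin{equation}\label{piece}
|z_i-x_{l-1}|<r\quad\text{for }i_{l-1}\le i<i_l,\qquad |z_{i_l}-x_{l-1}|\le r+1\le 2r.
\end{equation}
In particular, a chain of extent at least $D$ satisfies
\begin{equation}\label{Nbasic}
D/(2r)-1\le N(r)\le m.
\end{equation}

Given $1\le r'\le r$ and a complete piece $l$ at scale $r$, let $b_l$ be the number of $r'$-vertices whose index lies in $(i_{l-1},i_l]$. Let $\Pi_l$ be the polygonal line that runs from $x_{l-1}$ to $x_l$ through these vertices in order. Note that $\sum_{l\le N(r)}b_l\le N(r')$.

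\begin{lemma}\label{polygon}
The line $\Pi_l$ has $b_l+1$ edges, each of length at most $3r'$, and its total length is at most $(b_l+2)(r'+1)$. Consequently,
\begin{equation}\label{compare}
b_l\ge\frac{r}{r'+1}-2,\qquad\text{and}\qquad N(r)\le\frac{4r'}{r}N(r')\quad\text{if }r\ge8r'.
\end{equation}
\end{lemma}

\begin{proof}
Every point of the chain is within distance $r'$ of the last $r'$-vertex at or before it, and consecutive $r'$-vertices are within distance $r'+1$. If $b_l\ge1$, the first edge of $\Pi_l$ thus has length at most $2r'+1$, the last at most $r'$, and the others at most $r'+1$. If $b_l=0$, the only edge has length at most $2r'$. This proves the first sentence. The first bound in \eqref{compare} follows because $|x_l-x_{l-1}|\ge r$. For $r\ge8r'$ it gives $b_l\ge r/(2r')-2\ge r/(4r')$, and we sum over $l$.
\end{proof}

We next cut the Brownian path itself. For $r>0$, set $\sigma_0=0$ and
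\[
\sigma_{n+1}=\inf\{t>\sigma_n:\ |B(t)-B(\sigma_n)|=r/4\},\qquad S_n=B(\sigma_n).
\]
The interval $[\sigma_n,\sigma_{n+1})$ is the $n$-th \emph{$r$-block}, and $\nu(t)$ denotes the index of the block containing $t$. Let $W_n$ be the path of $B-S_n$ on $[\sigma_n,\sigma_{n+1}]$, rescaled by $1/r$ in space and by $1/r^2$ in time. Then $W_n$ is independent of $\mathcal G_n:=\mathcal F_{\sigma_n}$ and is $\mathcal G_{n+1}$-measurable. It has the law of $W$, a planar Brownian motion stopped on the circle of radius $1/4$.

For our chain and $r\ge1$, put $n_l=\nu(t_{i_l})$. The image of a block has diameter at most $r/2$, so $n_0<n_1<\dots<n_N\le n_{N+1}$.

\begin{definition}\label{def-visit}
A \emph{visit} of the $l$-th piece is an integer $n\in[n_{l-1},n_l)$ with $|S_n-S_{n_{l-1}}|\le3r$. We write $a_l$ for the number of these visits, and $U(r)=\sum_{l=1}^{N+1}a_l$.
\end{definition}

By \eqref{piece}, every time $t_i$ of the $l$-th piece satisfies $|S_{\nu(t_i)}-S_{n_{l-1}}|\le5r/2$. Since the steps of $S$ have length $r/4$, we obtain the following two facts.
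\begin{itemize}
\item[(V1)] If $t_i$ belongs to the $l$-th piece, then $\nu(t_i)$ is either a visit of this piece or equal to $n_l$.
\item[(V2)] If $n_{l-1}<n_l$, then both $n_{l-1}$ and $n_l-1$ are visits of the $l$-th piece.
\end{itemize}

The goal of this section is the following bound.

\begin{proposition}\label{visits}
There are integers $M\ge12$ and $K\ge1$ such that, with probability at least $1-T^{-5}$, every chain in $[0,T]$ satisfies
\[
U(r)\le KN(r)\qquad\text{for all }r\in\{1,M,M^2,\dots\}\text{ with }N(r)\ge(\log T)^7.
\]
\end{proposition}

\subsection{Codes and escapes}

Fix $r\ge1$. The \emph{code} of a chain is the sequence $(n_0;a_1,\dots,a_{N+1})$.

Conversely, any deterministic sequence of nonnegative integers of this form defines visits as follows. Start from $n_0$, and suppose that $n_{l-1}$ has been defined. Declare the first $a_l$ indices $n\ge n_{l-1}$ with $|S_n-S_{n_{l-1}}|\le3r$ to be the visits of piece $l$. Let $n_l$ be the last of them plus one, or $n_l=n_{l-1}$ if $a_l=0$. By neighbourhood recurrence of $B$, this procedure almost surely terminates. The visits that it produces are strictly increasing stopping times of $(\mathcal G_n)$.

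By (V2) and induction on $l$, the visits of a chain are exactly the visits produced by its code. The number of codes with prescribed $n_0$, $N$ and $U=\sum_la_l$ is $\binom{U+N}{N}$.

Let $v_1<\dots<v_{a_l}$ be the visits of piece $l$. The \emph{rounds} of this piece are the time intervals
\[
[\sigma_{v_{2+33(j-1)}},\ \sigma_{v_{2+33j}}],\qquad 1\le j\le(a_l-2)/33.
\]
For a chain, they lie inside $[t_{i_{l-1}},t_{i_l}]$, because $v_2>n_{l-1}$ and $v_{a_l}<n_l$. A round is an \emph{$H$-escape} if $B$ reaches distance $Hr$ from $S_{n_{l-1}}$ during it. Let $E_H(r)$ be the total number of $H$-escapes of all pieces.

\begin{lemma}\label{escape}
There is a constant $C_1$ such that the following holds for all large $T$, all $r\ge1$ and all $H\in[12,3T]$. With probability at least $1-T^{-10}$, every chain with $n_0\le T^2$ satisfies
\begin{equation}\label{esc}
U(r)\le C_1(\log H)^2\big(N(r)+1\big)+(\log T)^3+C_1\log H\cdot E_H(r).
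\end{equation}
\end{lemma}

\begin{proof}
Fix a code, and consider a round of piece $l$ that starts at time $\sigma_v$. Condition on $\mathcal G_v$, write $x=S_{n_{l-1}}$, and choose a unit vector $e$ with $(S_v-x)\cdot e\ge0$. With probability $3^{-32}$, each of the next $32$ steps of $S$ has scalar product at least $r/8$ with $e$. In that case $4r\le|S_{v+32}-x|\le11r$. From there, $B$ reaches distance $Hr$ from $x$ before distance $3r$ with probability at least $\log(4/3)/\log H$. If all this happens, at most $32$ further visits occur before distance $Hr$ is reached, so the round is an $H$-escape. Hence each round is an $H$-escape with conditional probability at least
\[
p:=\frac{3^{-32}\log(4/3)}{\log H}.
\]

The rounds are successive intervals between stopping times, and there are at least $(U-34(N+1))/33$ of them. If $U\ge100(N+1)$, this number is at least $U/50$. Comparison with a binomial variable and Chernoff's bound then give
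\begin{equation}\label{chernoff}
\P\big[E_H(r)\le pU/100\big]\le e^{-pU/400}.
\end{equation}

Put $\lambda=p/1600$. We have $\sum_{U\ge0}\binom{U+N}{N}e^{-\lambda U}=(1-e^{-\lambda})^{-(N+1)}$ and $-\log(1-e^{-\lambda})\le1/\lambda$. Therefore
\[
\binom{U+N}{N}\le e^{\lambda U+(N+1)/\lambda}\le e^{pU/800}\qquad\text{whenever }U\ge\lambda^{-2}(N+1).
\]
Now sum \eqref{chernoff} over all codes with $n_0\le T^2$, $U\ge\lambda^{-2}(N+1)$ and $U\ge(\log T)^3$. Since $1/p=O(\log T)$, the sum is at most
\[
(T^2+1)\sum_{U\ge(\log T)^3}U e^{-pU/800}\le T^{-10}.
\]
Outside an event of this probability, every code with $n_0\le T^2$ satisfies at least one of
\[
U<\lambda^{-2}(N+1),\qquad U<(\log T)^3,\qquad U<100E_H(r)/p.
\]
Each of these implies \eqref{esc} for a suitable $C_1$.
\end{proof}

\subsection{A recursive formula for the number of visits}

The next lemma is deterministic. It links two scales.

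\begin{lemma}\label{link}
For every chain, every $r\ge1$ and every $M\ge12$, we have $E_M(r)\le U(Mr)+1$.
\end{lemma}

\begin{proof}
Put $R=Mr$, and use primes for objects defined at scale $R$. During an $M$-escape, $B$ moves by at least $(M-3)r>R/2$. No $R$-block can therefore contain a whole escape. The rounds have disjoint interiors, so the starting times of distinct escapes lie in distinct $R$-blocks. It remains to show that each such block is either a visit at scale $R$ or the block $n'_{N'+1}$.

Let $u$ be the starting time of an escape of the $l$-th piece at scale $r$. Then $t_i\le u<t_{i+1}$ for some $i_{l-1}\le i<i_l$. By \eqref{piece},
\[
|B(u)-z_i|\le|B(u)-S_{n_{l-1}}|+|S_{n_{l-1}}-x_{l-1}|+|x_{l-1}-z_i|\le5r.
\]
Choose $k$ with $i'_{k-1}\le i<i'_k$. Then $n'_{k-1}\le\nu'(u)\le n'_k$, and \eqref{piece} at scale $R$ gives
\[
|S'_{\nu'(u)}-S'_{n'_{k-1}}|\le R/4+5r+R+R/4\le3R.
\]
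So $\nu'(u)$ is either a visit of the $k$-th piece at scale $R$ or equal to $n'_k$. In the latter case, either $n'_k=n'_{N'+1}$, or $n'_k$ is a visit of the next piece by (V2).
\end{proof}

Fix once and for all an integer $M\ge12$ with
\begin{equation}\label{chooseM}
C_1\log M\le\sqrt M.
\end{equation}
From now on, a \emph{scale} is one of the numbers $1,M,M^2,\dots$. Let $\Omega_T$ be the event that $\sup_{t\le T}|B(t)|\le T$ and that $\nu(T)\le T^2$ at every scale $r\le4T$. There are at most $\log T$ such scales. At each of them, the block durations are i.i.d.\ and stochastically dominate those at scale $1$. Standard exponential bounds thus give $\P[\Omega_T^c]\le T^{-10}$.

On $\Omega_T$, the interval $[0,T]$ lies in a single $r$-block whenever $r>4T$. At those scales, $N(r)=U(r)=0$ for every chain in $[0,T]$.

\begin{proof}[Proof of Proposition~\ref{visits}]
Intersect $\Omega_T$ with the events of Lemma~\ref{escape} for all scales $r\le4T$ and for both $H=M$ and $H=3T$. The intersection has probability at least $1-T^{-5}$. On it, consider any chain in $[0,T]$.

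There are no $3T$-escapes, since $|B|\le T$ on $[0,T]$. So \eqref{esc} with $H=3T$ gives the crude bound
\begin{equation}\label{crude}
U(r)\le2(\log T)^3\big(N(r)+1\big)
\end{equation}
at every scale. Next put $C_2=C_1(\log M)^2$. Combining \eqref{esc} for $H=M$ with Lemma~\ref{link} and \eqref{chooseM}, we get
\begin{equation}\label{recursion}
U(r)+1\le C_2\big(N(r)+1\big)+2(\log T)^3+\sqrt M\,\big(U(Mr)+1\big)
\end{equation}
at every scale.

Let $r$ be a scale with $N:=N(r)\ge(\log T)^7$, and let $J$ be the least integer with $M^J\ge N$. By \eqref{compare}, $N(M^jr)\le4M^{-j}N$ for all $j\ge0$. In particular $N(M^Jr)\le4$, and \eqref{crude} gives $U(M^Jr)+1\le11(\log T)^3$. Iterating \eqref{recursion} $J$ times and using $M^{J/2}\le\sqrt{MN}$, we obtain
\begin{align*}
U(r)&\le\sum_{j=0}^{J-1}M^{j/2}\Big(4C_2M^{-j}N+C_2+2(\log T)^3\Big)+11M^{J/2}(\log T)^3\\
&\le8C_2N+C_3\sqrt N(\log T)^3.
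\end{align*}
For large $T$ the last term is at most $N$. We may take any integer $K\ge8C_2+1$.
\end{proof}

\section{Estimates for the length of chains}\label{sec-length}

With $K$ as in Proposition~\ref{visits}, set
\[
\kappa=\frac1{16K+2},\qquad q=\big(e\,4^{K+1}\big)^{-8}.
\]
Chains of the stopped path $W$ are defined in the same way as chains of $B$. For $h\ge1$, let $\phi_h$ be the least integer $m$ such that
\[
\P\big[W\text{ has a }3M^{-h}\text{-chain of length at most $m$ and extent at least }\kappa\big]>q.
\]
This integer is positive. It is finite because $\kappa<1/4$ and $W$ is uniformly continuous. Define
\begin{equation}\label{Delta}
\Delta=\limsup_{h\to\infty}\frac{\log\phi_h}{h\log M}\in[0,\infty].
\end{equation}
Finiteness of $\Delta$ is part of Theorem~\ref{main} and is checked in Section~\ref{sec-proof}.

\begin{proposition}\label{length}
We have $\Delta>1$, and the following hold.
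\begin{itemize}
\item[(1)] For every $s\in(0,\Delta)$ there is $C=C(s)$ such that, with probability at least $1-T^{-4}$,
\[
\ell(T,D)\ge D^s\qquad\text{for all }D\ge(\log T)^C.
\]
\item[(2)] For every $s>\Delta$ and $a\in(0,1/2)$, we have $\P[\ell(T,T^a)\le T^{as}]\to1$ as $T\to\infty$.
\end{itemize}
\end{proposition}

The proof applies one estimate on rare blocks to two different events. We give that estimate first.

\subsection{Good pieces}

Let $\mathcal A$ be a measurable set of paths. We call the block $n$ \emph{marked} if $W_n\in\mathcal A$.

\begin{definition}
A complete piece $l$ is \emph{$\mathcal A$-good} if $a_l\le8K$ and neither its visits nor the block $n_l$ are marked.
\end{definition}

\begin{lemma}\label{good}
Suppose that $\P[W\in\mathcal A]\le q$. With probability at least $1-T^{-4}$, for every chain in $[0,T]$ and every scale $r$ with $N(r)\ge(\log T)^7$, at least half of the complete pieces are $\mathcal A$-good.
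\end{lemma}

\begin{proof}
Fix a scale and a code with $U\le KN$. Its visits are strictly increasing stopping times, so the paths $W_n$ at these visits are independent copies of $W$. The probability that at least $N/8$ of the visits are marked is thus at most $2^{KN}q^{N/8}$. Given $n_0$ and $N\ge1$, the number of codes with $U\le KN$ is
\[
\binom{KN+N+1}{N+1}\le2^{(K+2)N}.
\]
By the choice of $q$, the product of these two bounds is $e^{-N}$.

Sum over $n_0\le T^2$, over $N\ge(\log T)^7$ and over the scales $r\le4T$. Then intersect with $\Omega_T$ and with the event of Proposition~\ref{visits}. We find that, with probability at least $1-T^{-4}$, every chain and scale as in the statement have $U(r)\le KN(r)$ and fewer than $N(r)/8$ marked visits.

On this event, at most $N/8$ pieces have $a_l>8K$. For $l<N$, the block $n_l$ is a visit of piece $l+1$ by (V2). So each marked visit affects at most two of the pieces $l<N$. Counting the piece $l=N$ separately, at most $N/8+N/4+1\le N/2$ complete pieces fail to be good.
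\end{proof}

\begin{lemma}\label{oneblock}
Let $A\ge48K$ and $r'=r/A\ge1$. Consider an $\mathcal A$-good piece $l$ at scale $r$, and let $e$ be the unit vector in the direction of $x_l-x_{l-1}$. Then $\Pi_l$ has consecutive vertices $y_0,\dots,y_j$ whose times lie in a single unmarked block and which satisfy $(y_j-y_0)\cdot e\ge\kappa r$.
\end{lemma}

\begin{proof}
By (V1), the times of the vertices of $\Pi_l$ lie in at most $8K+1$ blocks, all unmarked. These times are nondecreasing. The vertices therefore split into at most $8K+1$ consecutive groups, one for each block. At most $8K$ edges join different groups, and by Lemma~\ref{polygon} their total length is at most $24Kr/A\le r/2$. The whole line advances by at least $r$ in the direction $e$. Hence some group advances by at least $r/(2(8K+1))=\kappa r$.
\end{proof}

\subsection{Growth under refinement}

Call $s>0$ \emph{admissible} if there are a scale $A>1$ and a number $r_0\ge A$ with the following property. For all large $T$, with probability at least $1-T^{-4}$, every chain in $[0,T]$ satisfies
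\begin{equation}\label{adm}
N(r/A)\ge A^sN(r)\qquad\text{for all scales }r\ge r_0\text{ with }N(r)\ge(\log T)^7.
\end{equation}

\begin{lemma}\label{iterate}
If $s'$ is admissible and $0<s<s'$, then the conclusion of Proposition~\ref{length}(1) holds for $s$.
\end{lemma}

\begin{proof}
Work on the event in \eqref{adm} for $s'$. Take a chain of length $m$ and extent at least $D\ge(\log T)^C$, where $C\ge8$. Let $r$ be the largest power of $A$ not exceeding $D/(4(\log T)^7)$. Then $r\ge r_0$ for large $T$, and $N(r)\ge(\log T)^7$ by \eqref{Nbasic}.

Apply \eqref{adm} repeatedly until the scale falls below $r_0$. The number of pieces increases at each step, so the condition on $N$ persists. By \eqref{Nbasic},
\[
m\ge\Big(\frac r{r_0}\Big)^{s'}\ge\Big(\frac{D}{4Ar_0(\log T)^7}\Big)^{s'}.
\]
This is at least $D^s$ if $C$ is large enough in terms of $s$ and $s'$.
\end{proof}

We now use Pemantle's theorem \cite[Theorem 1.2]{Pem97}: almost surely, the range of planar Brownian motion on a bounded time interval contains no nondegenerate line segment.

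\begin{lemma}\label{gain}
Some $s>1$ is admissible.
\end{lemma}

\begin{proof}
For $\varepsilon\in(0,1)$, let $\mathcal A_\varepsilon$ be the set of paths whose range contains points $y_0,\dots,y_j$, for some $j$, such that
\begin{equation}\label{flat}
|y_j-y_0|\ge\kappa,\qquad\max_i|y_i-y_{i-1}|\le\varepsilon,\qquad\sum_{i=1}^j|y_i-y_{i-1}|\le|y_j-y_0|+2\varepsilon.
\end{equation}
These sets are countable unions of closed sets, and they decrease as $\varepsilon\downarrow0$.

Suppose that $W\in\mathcal A_\varepsilon$. By the last condition in \eqref{flat}, all the points $y_i$ are within distance $O(\sqrt\varepsilon)$ of the segment $[y_0,y_j]$. By the middle condition, every point of this segment is then within distance $O(\sqrt\varepsilon)$ of some $y_i$. The range of $W$ is compact. So if $W$ belongs to every $\mathcal A_\varepsilon$, its range contains a segment of length at least $\kappa$. By Pemantle's theorem, we can fix $\varepsilon$ with $\P[W\in\mathcal A_\varepsilon]\le q$.

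Choose a scale $A\ge\max\{48K,20/\varepsilon\}$ and put $r_0=10A/\varepsilon$. Work on the event of Lemma~\ref{good} for $\mathcal A_\varepsilon$. Let $r\ge r_0$ be a scale with $N(r)\ge(\log T)^7$, and let $r'=r/A$. We claim that every good piece satisfies
\begin{equation}\label{long}
b_l>(1+\varepsilon)A.
\end{equation}

Suppose that \eqref{long} fails for a good piece. By Lemma~\ref{polygon}, the edges of $\Pi_l$ have length at most $3r/A\le\varepsilon r$, and its total length is at most
\[
\big((1+\varepsilon)A+2\big)(r'+1)\le(1+2\varepsilon)r\le|x_l-x_{l-1}|+2\varepsilon r.
\]
For each edge, consider its length minus its advance in the direction $e$ of Lemma~\ref{oneblock}. These differences are nonnegative, and their sum is at most $2\varepsilon r$. The same bound therefore holds for the sum over the group $y_0,\dots,y_j$ supplied by that lemma. After translation and rescaling by $1/r$, this group satisfies \eqref{flat}. Its block is then marked, which is a contradiction. This proves \eqref{long}.

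By \eqref{compare}, every complete piece has $b_l\ge r/(r'+1)-2\ge(1-\varepsilon/5)A$. At least half of them satisfy \eqref{long}, so
\[
N(r/A)\ge\sum_{l\le N(r)}b_l\ge(1+2\varepsilon/5)\,A\,N(r).
\]
This is \eqref{adm} with $s=1+\log(1+2\varepsilon/5)/\log A$.
\end{proof}

\begin{lemma}\label{optimal}
Every $s\in(0,\Delta)$ is admissible.
\end{lemma}

\begin{proof}
By \eqref{Delta}, there is $h$ such that $A=M^h$ satisfies $A\ge48K$ and $(\phi_h-1)/2\ge A^s$. Let $\mathcal A$ be the set of paths that have a $(3/A)$-chain of length less than $\phi_h$ and extent at least $\kappa$. Then $\P[W\in\mathcal A]\le q$ by the definition of $\phi_h$.

Consider an $\mathcal A$-good piece at a scale $r\ge A$. After rescaling, the group $y_0,\dots,y_j$ of Lemma~\ref{oneblock} gives a $(3/A)$-chain of extent at least $\kappa$ in an unmarked block. Hence $b_l+1\ge j\ge\phi_h$. On the event of Lemma~\ref{good}, we conclude that
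\[
N(r/A)\ge\tfrac12(\phi_h-1)N(r)\ge A^sN(r)
\]
whenever $N(r)\ge(\log T)^7$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{length}]
Part (1) follows from Lemmas~\ref{iterate} and~\ref{optimal}.

For part (2), let $h$ be the least integer with $\kappa M^h/3\ge T^a$, and put $r=M^h/3$. Consider the first $k=\lceil\log T\rceil$ of the $r$-blocks. Their total duration has mean $kr^2/32=o(T)$, so they end before time $T$ with probability tending to $1$. Each of them, independently and with probability greater than $q$, yields a $1$-chain of length at most $\phi_h$ and extent at least $\kappa r\ge T^a$. Since $M^h=O(T^a)$ and $s>\Delta$, we have $\phi_h\le T^{as}$ for large $T$. This proves (2).

Finally, Lemmas~\ref{iterate} and~\ref{gain} give $s_0>1$ such that $\ell(T,T^{1/4})\ge T^{s_0/4}$ with probability tending to $1$. By part (2), this forces $\Delta\ge s_0>1$.
\end{proof}

\section{Proof of the main results}\label{sec-proof}

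\subsection{Subsequences of the random walk}

\begin{proof}[Proof of Theorem~\ref{walk}]
The rotated coordinates of $X$ are independent one-dimensional simple random walks. Applying the Koml\'os--Major--Tusn\'ady theorem \cite{KMT75} to each of them, we can couple $X$ with $B$ so that
\[
\max_{k\le n}|X_k-B(k/2)|\le C_4\log n
\]
with probability at least $1-n^{-4}$. Put $\rho=1+2C_4\log n$. On this event, the times $k_i/2$ of any path as in the theorem form a $\rho$-chain of extent at least $D-\rho$. For the Brownian motion $t\mapsto B(\rho^2t)/\rho$, they correspond to a chain in $[0,n]$ of extent at least $D/\rho-1$.

Choose $s'\in(s,\Delta)$ and apply Proposition~\ref{length}(1) to this Brownian motion, with $T=n$ and exponent $s'$. If $C$ is large enough, then with probability at least $1-2n^{-4}$ all such paths with $D\ge(\log n)^C$ satisfy
\[
m\ge(D/\rho-1)^{s'}\ge D^s.\qedhere
\]
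\end{proof}

\begin{proof}[Proof of Corollary~\ref{runs}]
If $D/(2w)<(\log n)^C$, the bound holds. Otherwise, let $D_1,\dots,D_w$ be the distances between the endpoints of the runs. Their sum is at least $D$, so those with $D_j\ge D/(2w)$ sum to at least $D/2$. Theorem~\ref{walk} applies to each of these runs, after reversing it if it is decreasing. Hence
\[
m\ge\sum_{j:\,D_j\ge D/(2w)}D_j^s\ge\frac D2\Big(\frac D{2w}\Big)^{s-1},
\]
and we solve for $w$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}[Proof of the bounds on $\Delta$ and of part (2)]
We have $\Delta>1$ by Proposition~\ref{length}. The loop erasure of $X$, stopped on leaving the disc of radius $R$, has expected length $R^{5/4+o(1)}$ \cite{Ken00,Mas09}. It is a subsequence of the walk, and its endpoints are at distance at least $R$. Moreover, the walk leaves the disc before time $R^3$ with probability tending to $1$. Theorem~\ref{walk} and Markov's inequality now show that every $s\in(1,\Delta)$ is at most $5/4$. Thus $\Delta\le5/4$. Part (2) follows from the two parts of Proposition~\ref{length}.
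\end{proof}

\begin{proof}[Proof of part (1)]
By Brownian scaling, it suffices to treat curves $\gamma=B\circ\tau$ with $\tau\le1$. It also suffices to prove, for each fixed $s\in(1,\Delta)$, that almost surely all of them have dimension at least $s$.

Apply Proposition~\ref{length}(1) with $T=4^j$, rescale, and use the Borel--Cantelli lemma. Almost surely, for all large $j$ and all $D\ge(2j)^C$,
\begin{equation}\label{allj}
\text{every $2^{-j}$-chain in $[0,1]$ of extent at least $2^{-j}D$ has length at least $D^s$.}
\end{equation}

Fix such a Brownian path and a chronological curve $\gamma$. By a \emph{subcurve} we mean the restriction of $\gamma$ to a closed interval. Take $j_0$ large and set
\[
j_{i+1}=j_i+\lceil(\log j_i)^2\rceil,\qquad\rho_i=2^{-j_i},\qquad L_i=\rho_i/\rho_{i+1}.
\]
We may assume that $\gamma$ has diameter at least $\rho_0$. Since $L_i$ grows faster than any power of $j_{i+1}$, we may also assume that \eqref{allj} applies with $j=j_{i+1}-3$ and $D=L_i/8$, for every $i$.

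\smallskip
\emph{Claim. Every subcurve of diameter $\rho_i$ contains at least $(L_i/8)^s$ subcurves of diameter $\rho_{i+1}$ whose ranges are at mutual distance at least $\rho_{i+1}$.}
\smallskip

Write $\rho=\rho_{i+1}$. Let $P$ be a maximal subset of the range of the given subcurve whose points are at mutual distance at least $3\rho$. The open discs of radius $3\rho$ centred at the points of $P$ cover this range. Choose parameters $u_0<u_*$ of the subcurve with $|\gamma(u_*)-\gamma(u_0)|=\rho_i$. Given $u_k<u_*$, pick a disc $Q$ of the cover that contains $\gamma(u_k)$, and set
\[
u_{k+1}=\sup\{u\le u_*:\ \gamma(u)\in Q\}.
\]
Then $u_{k+1}>u_k$ and $|\gamma(u_{k+1})-\gamma(u_k)|\le6\rho$. If $u_{k+1}<u_*$, then $\gamma$ avoids $Q$ on $[u_{k+1},u_*]$, so no disc is picked twice. We therefore reach $u_*$ in at most $\#P$ steps.

The times $\tau(u_k)$ are nondecreasing. They form an $8\rho$-chain of extent $\rho_i=8\rho\cdot L_i/8$, and \eqref{allj} gives $\#P\ge(L_i/8)^s$. By continuity, each point of $P$ lies on a subcurve of diameter exactly $\rho$ inside the given one. The ranges of these subcurves are at mutual distance at least $\rho$. This proves the claim.

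Start from one subcurve of diameter $\rho_0$ and apply the claim repeatedly. The ranges in generation $i$ are compact, have diameter $\rho_i$, and are at mutual distance at least $\rho_i$. Give mass $1$ to the initial range, and divide the mass of each range equally among its children. This defines a probability measure $\mu$ on the range of $\gamma$. Because $i=o(j_i)$, each set of generation $i$ has mass at most
\[
\prod_{k<i}(L_k/8)^{-s}=8^{si}(\rho_i/\rho_0)^s=\rho_i^{\,s-o(1)}.
\]
A Borel set $F$ with $\rho_{i+1}\le\operatorname{diam}F<\rho_i$ meets at most one set of generation $i$. Since $j_{i+1}/j_i\to1$, it follows that $\mu(F)\le(\operatorname{diam}F)^{s-o(1)}$, uniformly as $\operatorname{diam}F\to0$. By the mass distribution principle \cite[Chapter 4]{MP10}, the range of $\gamma$ has Hausdorff dimension at least $s$.
\end{proof}

\end{document}
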